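\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ent}{\mathrm{Ent}_\gamma}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\uloc}[1]{\langle\!\langle #1\rangle\!\rangle}


\begin{document}

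\title[Sharp scaling for conservative SPDEs]{The sharp scaling regime for large deviations of conservative stochastic PDEs on the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study generalized Dean--Kawasaki equations on $\R^d$ driven by translation-invariant noise of intensity $\ve$ and correlation length $\alpha$. We prove well-posedness without assuming decay or differentiability of the noise. We then show that the solutions satisfy the large deviations principle of macroscopic fluctuation theory whenever $\alpha\to0$ and $\ve\alpha^{-d}\to0$. For the Dean--Kawasaki and porous medium coefficients, the condition $\ve\alpha^{-d}\to0$ is also necessary. The previous result required a spatial cutoff of the noise and $\ve\alpha^{-d-2}\to0$ at a rate depending on the cutoff.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the scaling regime in which the solutions of
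\begin{equation}\label{spde}
\partial_t\rho=\Delta\Phi(\rho)-\nabla\cdot(\sigma(\rho)\circ\dd\xi)\;\;\text{in}\;\;\R^d\times(0,T),\qquad \xi=\sqrt{\ve}\,\kappa^\alpha*W,
\end{equation}
obey the large deviations principle of macroscopic fluctuation theory. Here $\dd W$ is an $\R^d$-valued space-time white noise and $\kappa^\alpha$ is a convolution kernel of scale $\alpha$. The model coefficients are
\begin{equation}\label{model}
\Phi(\rho)=\rho^m\quad\text{and}\quad\sigma(\rho)=\rho^{m/2}\quad\text{for}\;\;m\in[1,\infty),
\end{equation}
and $m=1$ is the Dean--Kawasaki equation. The predicted rate function is
\begin{equation}\label{rate}
I_{\rho_0}(\rho)=\tfrac12\inf\big\{\norm{g}_{L^2(\R^d\times[0,T])}^2\colon\partial_t\rho=\Delta\Phi(\rho)-\nabla\cdot(\sigma(\rho)g),\;\rho(0)=\rho_0\big\},
\end{equation}
where the skeleton equation is understood as in Definition~\ref{def_skel}.

Fehrman and Gess \cite{FG26} proved well-posedness and a large deviations principle for initial data with finite entropy relative to a constant $\gamma>0$, under two restrictions. First, the variance of $\nabla\cdot\xi$ has to be bounded and integrable in space. This excludes the noise in \eqref{spde}, which they replace by a spatially constant noise beyond a distance $A^{-1/2}$. Second, their large deviations principle requires $\ve\alpha^{-d-2}A^{-d/2}\to0$ with $A\to0$. Both restrictions come from the It\^o term in the entropy estimate. Neither is suggested by the particle picture, in which $\ve$ is the mass of a particle and one only expects to need that the number $\alpha^d/\ve$ of particles in a correlation cell diverges.

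We remove both restrictions. Let $\mathcal B$ be the set of nonnegative, bounded functions on $\R^d$ which, if $m=1$, are also bounded away from zero. The first result treats translation-invariant noise, for any compactly supported kernel in $L^2$.

\begin{thm}[cf.\ Theorems~\ref{thm_unique} and \ref{thm_exist}]\label{main1}
Under Assumptions~\ref{as_coef} and \ref{as_noise}, for every $\ve,\alpha>0$ and $\rho_0\in\mathcal B$, equation \eqref{spde} has a unique solution in the sense of Definition~\ref{def_sol}. Ordered initial data give ordered solutions, and any two solutions satisfy, $\P$-a.s.\ for almost every $t$,
\begin{equation}\label{contraction}
\norm{\rho^1(t)-\rho^2(t)}_{L^1(\R^d)}\le\norm{\rho^1_0-\rho^2_0}_{L^1(\R^d)}.
\end{equation}
\end{thm}

By \eqref{contraction}, the solution map extends uniquely to every $\rho_0$ at zero $L^1(\R^d)$-distance from $\mathcal B$. This includes the set $\Ent$ of nonnegative functions with finite relative entropy
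\[
\HH(\rho_0)=\int_{\R^d}\big(\rho_0\log(\rho_0/\gamma)-\rho_0+\gamma\big).
\]
For data outside $\mathcal B$, ``solution'' refers to this extension. The second result is the main one.

\begin{thm}[cf.\ Theorems~\ref{thm_ldp} and \ref{thm_sharp}]\label{main2}
Let Assumptions~\ref{as_coef} and \ref{as_noise} hold, and let $\alpha=\alpha^\ve\to0$ as $\ve\to0$.
\begin{enumerate}[(i)]
\item Suppose that $\ve\alpha^{-d}\to0$. Let $\rho_0^\ve\in\Ent$ have uniformly bounded entropy and converge to $\rho_0$ in distributions. Then the solutions $\rho^\ve$ of \eqref{spde} started from $\rho_0^\ve$ satisfy the large deviations principle on $L^1([0,T];L^1_\loc(\R^d))$ with speed $\ve^{-1}$ and good rate function $I_{\rho_0}$.
\item For the coefficients \eqref{model} and $\rho_0^\ve\equiv\gamma$, this large deviations principle holds only if $\ve\alpha^{-d}\to0$.
\end{enumerate}
\end{thm}

Both theorems hold in every dimension. They cover \eqref{model} for every $m\ge1$, and the zero range case in which $\Phi'$ is bounded above and below and $\sigma=\Phi^{1/2}$. In three respects they are narrower than \cite{FG26}: we include no first-order drift, we assume power-type growth of the coefficients, and we give no intrinsic characterization of the solution for data outside $\mathcal B$.

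In the regime of Theorem~\ref{main2} the entropy estimate diverges, so a different method is needed. An estimate in $H^{-1}$ sees only the variance $\theta\simeq\ve\alpha^{-d}$ of the noise, but it is supercritical for $L^2$-controls. An estimate in $L^1$ is critical for such controls, but it sees the gradient of the noise. We combine the two in the functional
\[
\F_\lambda(z)=\max_{0\le\vp\le\omega}\int\Big(z\vp-\frac1{2\lambda}|\nabla\vp|^2\Big),
\]
where $\omega$ is a cutoff function. The maximizer solves a double obstacle problem. We apply $\F_\lambda$ to the difference between the controlled SPDE and the skeleton equation. The noise then costs $O(\lambda\theta)$, while the control costs $O(1)$ for each $\lambda$. However, the control terms for different dyadic values of $\lambda$ are almost orthogonal. Averaging over about $|\log\theta|$ such values reduces their cost to $O(1/|\log\theta|)$.

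\subsection{Comments on the literature}
The kinetic solution theory for \eqref{spde} with square-root coefficients is due to Fehrman and Gess \cite{FG24}. On the torus, they proved the large deviations principle under $\ve K^{d+2}\to0$, for a frequency cutoff $K\simeq\alpha^{-1}$ \cite{FG23}. Related results are those of Dirr, Fehrman, and Gess \cite{DFG} for the exclusion process and of Popat \cite{Pop} on bounded domains. The recent theorem of Ji \cite{Ji} for Coulomb interactions in $d=2$ assumes $\ve K^4\to0$. We know of no earlier result that reaches the exponent $d$, even on the torus. The whole-space skeleton equation and the link with the zero range process are treated by Fehrman, Gess, and Heydecker \cite{FGH}. Gess and Heydecker \cite{GH} removed a scaling restriction for a particle approximation of the porous medium equation by a multiscale argument.

The $H^{-1}$ method for stochastic porous media equations is classical \cite{LR}. Djurdjevac, Kremp, and Perkowski \cite{DKP} used a variational approach for a Dean--Kawasaki equation with Lipschitz coefficients and small It\^o noise, and anticipated that Stratonovich noise could be handled under weaker assumptions. A regularizing effect of Stratonovich noise on $\log\rho$ was found by Fehrman \cite{Feh}. Our use of subharmonic time integrals follows Herrero and Pierre \cite{HP}. The renormalization of the skeleton equation follows the strategy of \cite{FG23,FGH}, and one test function in Section~\ref{sec_apriori} is a partial balayage in the sense of Gustafsson and Sakai \cite{GS}. The logarithmic gain is reminiscent of the estimates of Crippa and De Lellis \cite{CDL}. The passage from controlled equations to large deviations is that of Budhiraja, Dupuis, and Maroulas \cite{BD,BDM}.

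\subsection{Overview}
Section~\ref{sec_setting} states the assumptions and defines solutions. Section~\ref{sec_functional} proves an It\^o inequality for $\F_\lambda$, from which Sections~\ref{sec_unique} and \ref{sec_exist} derive uniqueness and existence. Section~\ref{sec_ldp} treats the skeleton equation, controls the cutoff errors, compares the controlled SPDE with the skeleton equation, and proves Theorem~\ref{main2}.

\section{Weak solutions of \eqref{spde}}

\subsection{The setting and the noise}\label{sec_setting}

\begin{assumption}\label{as_coef}
The functions $\Phi,\sigma\in C([0,\infty))\cap C^1((0,\infty))$ vanish at zero, and $\Phi'$ is locally Lipschitz on $(0,\infty)$. There exist $m\in[1,\infty)$ and $c,C>0$ such that, for all $s>0$,
\[
cs^{m-1}\le\Phi'(s)\le Cs^{m-1}\quad\text{and}\quad\sigma'(s)^2\le Cs^{m-2}.
\]
\end{assumption}

\begin{assumption}\label{as_noise}
The process $W$ is a cylindrical Wiener process on $L^2(\R^d)^d$. The kernel $\kappa\in L^2(\R^d)$ has compact support and integral one, and $\kappa^\alpha=\alpha^{-d}\kappa(\cdot/\alpha)$.
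\end{assumption}

Expanding $W$ in an orthonormal basis gives $\xi=\sum_kf_kW^k$, for independent $d$-dimensional Brownian motions $W^k$, with
\[
\sum_kf_k(x)^2=\theta:=\ve\alpha^{-d}\norm{\kappa}_2^2.
\]
Let $\Sigma(s)=\int_1^s(\sigma')^2$ and $\Phi_\theta=\Phi+\frac\theta2\Sigma$. The value $\Sigma(0)$ is finite if $m>1$, and may be $-\infty$ if $m=1$. As in \cite{FG26}, we interpret \eqref{spde} through its It\^o form
\begin{equation}\label{ito_form}
\dd\rho=\Delta\Phi_\theta(\rho)\dd t-\nabla\cdot(\sigma(\rho)\dd\xi).
\end{equation}
We write $m'=(m+1)/m$.

\begin{definition}\label{def_sol}
A solution with initial data $\rho_0\in\mathcal B$ is a nonnegative, predictable process $\rho$, continuous in $H^{-1}_\loc(\R^d)$, that satisfies $\rho(0)=\rho_0$, solves \eqref{ito_form} in distributions, and obeys
\begin{equation}\label{class}
\sup_{x\in\R^d}\E\int_0^T\!\!\int_{B_1(x)}\big(\rho^{m+1}+|\Sigma(\rho)|^{m'}\big)<\infty.
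\end{equation}
\end{definition}

The existence of a continuous version follows from the other conditions, by \cite[Theorem~4.2.5]{LR} applied to a spatial cutoff of $\rho$ with $V=L^{m+1}$ and $H=H^{-1}$.

For two values $r,s\ge0$ we write $z=r-s$ and $[f]=f(r)-f(s)$. Assumption~\ref{as_coef} and the Cauchy--Schwarz inequality give
\begin{equation}\label{elem}
z[\Phi]\ge c(r\vee s)^{m-1}z^2\ge c|z|^{m+1},\qquad[\sigma]^2\le z[\Sigma],\qquad[\sigma]^2\le C(r\vee s)^{m-2}z^2\le C|[\Phi]|.
\end{equation}
Distinguishing the cases $a\le q(r\vee s)$ and $a>q(r\vee s)$, we obtain for all $a\ge0$ and $q>0$ that
\begin{equation}\label{young}
[\sigma]^2a\le C\big(q\,z[\Phi]+q^{-m}a^{m+1}\big).
\end{equation}
Fix $\psi\in C_c^\infty(B_2)$ with $\one_{B_1}\le\psi\le1$, and let $\omega_R=\psi(\cdot/R)^{2d+2}$. We will also use the following fact, proved by iteration. If $y(R)=O(R^d)$ and $e(2R)\le2^de(R)$, then
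\begin{equation}\label{iterate}
y(R)\le2^{-d-1}y(2R)+e(R)\;\text{ for all }R\in\{R_0,2R_0,4R_0,\dots\}\quad\Longrightarrow\quad y(R_0)\le2e(R_0).
\end{equation}

\subsection{The comparison functional}\label{sec_functional}

Let $B$ be a ball, let $\K\subset H^1_0(B)$ be a closed convex set containing zero, and let $\lambda>0$. For $z\in H^{-1}(B)$ define
\begin{equation}\label{functional}
\F(z)=\max_{\vp\in\K}\Big(\langle z,\vp\rangle-\frac1{2\lambda}\norm{\nabla\vp}_2^2\Big).
\end{equation}
The maximizer $\vp=\vp(z)$ is the projection of $\lambda(-\Delta)^{-1}z$ onto $\K$. It is the derivative of $\F$, it is $\lambda$-Lipschitz from $H^{-1}$ to $H^1_0$, and it satisfies $\norm{\nabla\vp}_2^2\le2\lambda\F(z)$. The remainder
\[
\mathcal R(z,h)=\F(z+h)-\F(z)-\langle h,\vp(z)\rangle
\]
therefore lies between $0$ and $\frac\lambda2\norm{h}_{H^{-1}}^2$.

\begin{lem}\label{lem_ito}
Let $\dd Z=A\dd t+\sum_kH_k\dd w^k$ be an It\^o process in $H^{-1}(B)$ with $\F(Z_0)=0$, driven by independent real Brownian motions. Let $Q_t\le\lambda\norm{\cdot}^2_{H^{-1}}$ be predictable quadratic forms such that $\limsup_{\delta\to0}2\delta^{-2}\mathcal R(Z_t,\delta h)\le Q_t(h)$ for every $h$. Then, for every stopping time $\tau\le T$ for which the right-hand side converges absolutely,
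\[
\E\F(Z_\tau)\le\E\int_0^\tau\Big(\langle A,\vp(Z)\rangle+\frac12\sum_kQ(H_k)\Big).
\]
\end{lem}

\begin{proof}
By localization and Fatou's lemma we may assume that $Z$ is constant after $\tau$, and that $\sup\norm{Z}$, $\int\norm{A}$, and $\int\sum_k\norm{H_k}^2$ are bounded. For $\delta>0$,
\[
\frac1\delta\E\int_0^T\big(\F(Z_{t+\delta})-\F(Z_t)\big)\dd t=\E\int_0^T\Big\langle\frac1\delta\int_t^{t+\delta}A,\vp(Z_t)\Big\rangle\dd t+\frac1\delta\E\int_0^T\mathcal R(Z_t,Z_{t+\delta}-Z_t)\dd t.
\]
As $\delta\to0$, the left-hand side converges to $\E\F(Z_\tau)$, and the first term on the right converges to $\E\int\langle A,\vp(Z)\rangle$. In $L^2(\Omega\times[0,T];H^{-1})$ we have
\[
Z_{t+\delta}-Z_t=\sum_kH_k(t)(w^k_{t+\delta}-w^k_t)+o(\sqrt\delta).
\]
Moreover, $|\mathcal R(z,h)-\mathcal R(z,h')|\le\lambda(\norm{h}+\norm{h'})\norm{h-h'}$. Hence the last term equals
\[
\delta^{-1}\E\int_0^T\mathcal R\Big(Z_t,\sqrt\delta\sum_kH_k(t)\Gamma_k\Big)\dd t+o(1),
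\]
for standard Gaussian variables $\Gamma_k$ that are independent of each other and of everything else. The reverse Fatou lemma completes the proof.
\end{proof}

Except in one step of Section~\ref{sec_apriori}, we take $\K=\{0\le\vp\le\omega\}$ for a nonnegative $\omega\in C_c^\infty(B)$. For $z\in L^{m+1}(B)$, the Lewy--Stampacchia inequality \cite[Chapter~4]{Tro} states that
\[
\min(\lambda z,-\Delta\omega)\le-\Delta\vp\le\max(\lambda z,0).
\]
Thus $\vp\in W^{2,m+1}(\R^d)$. Let $\mu=\lambda z+\Delta\vp$, and split $\{\omega>0\}$ into
\[
\N=\{\mu=0\},\qquad\CC^+=\{\mu>0\},\qquad\CC^-=\{\mu<0\}.
\]
Almost everywhere on $\CC^+$ we have $\vp=\omega$, $\nabla\vp=\nabla\omega$, and $\lambda z>-\Delta\omega$. Almost everywhere on $\CC^-$ we have $\vp=0$, $\nabla\vp=0$, and $z<0$. Consequently,
\begin{gather}
\Delta\vp=-\lambda z\one_{\N}+\Delta\omega\one_{\CC^+},\label{lap}\\
\lambda\F(z)=\int_{\CC^+}\mu\omega+\frac12\norm{\nabla\vp}_2^2,\qquad\int_{\N^c}z_+\omega\le\F(z)+\frac1\lambda\int\omega|\Delta\omega|.\label{lower}
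\end{gather}
The Gagliardo--Nirenberg and Calder\'on--Zygmund inequalities give
\begin{equation}\label{gn}
\norm{\nabla\vp}_{2m+2}^2\le C\norm{\vp}_\infty\norm{\Delta\vp}_{m+1}.
\end{equation}
The next proposition is the basic tool. Its point is that the It\^o term is confined to the set $\N$ on which the diffusion dissipates.

\begin{prop}\label{prop_ito}
Let $\xi=\sum_kf_kW^k$ be any noise with $\sum_kf_k^2=\theta$, and let $\tau\le T$ be a stopping time. Let $z,v,F,G$ be predictable, with $z$ continuous in $H^{-1}_\loc$. Suppose that on a neighborhood $B'$ of $\overline B$ we have $z(0)\le0$,
\[
\dd z=\Delta v\dd t-\nabla\cdot(F\dd t+G\dd\xi),\qquad\E\int_0^\tau\!\!\int_{B'}\Big(|z|^{m+1}+|v|^{m'}+|F|^{\frac{2m+2}{2m+1}}+G^2\Big)<\infty.
\]
Then
\begin{equation}\label{basic}
\E\F(z_\tau)+\lambda\E\int_0^\tau\!\!\int_{\N}\Big(zv-\frac\theta2G^2\Big)\le\E\int_0^\tau\!\!\int_{\CC^+}v\Delta\omega+\E\int_0^\tau\!\!\int F\cdot\nabla\vp.
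\end{equation}
\end{prop}

\begin{proof}
\emph{The second derivative.} Fix $z\in L^{m+1}(B)$. For $\vp+\delta\zeta\in\K$ with $\delta>0$, we have $\mu\zeta\le0$. Expanding \eqref{functional} around $\vp$ therefore gives
\[
\lambda\delta^{-2}\mathcal R(z,\delta h)=\max_{\vp+\delta\zeta\in\K}\Big(\lambda\langle h,\zeta\rangle-\frac12\norm{\nabla\zeta}_2^2-\frac1\delta\int|\mu\zeta|\Big).
\]
The maximizers are bounded in $H^1_0$ and satisfy $\int|\mu\zeta|=O(\delta)$. Their weak limit points lie in the closed subspace $V$ of functions that vanish almost everywhere outside $\N$. So Lemma~\ref{lem_ito} applies with $Q(h)=\lambda\norm{h}_{V^*}^2$. Gradients of functions in $V$ also vanish almost everywhere outside $\N$. By Plancherel's theorem, for $f\in L^2(B)$,
\begin{equation}\label{hessian}
\sum_{i=1}^dQ(\partial_if)\le\lambda\sum_{i=1}^d\norm{\partial_i(f\one_\N)}^2_{\dot H^{-1}(\R^d)}=\lambda\int_\N f^2.
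\end{equation}

\emph{Mollification.} Let a subscript $\ell$ denote convolution with a standard mollifier, and let $\vp^\ell,\mu^\ell,\N^\ell,\CC^{\pm,\ell}$ be the objects associated with $z_\ell$. Jensen's inequality gives $\sum_k|(Gf_k)_\ell|^2\le\theta(G^2)_\ell$. By Lemma~\ref{lem_ito} and \eqref{hessian},
\[
\E\F(z_\ell(\tau))\le\E\int_0^\tau\!\!\int\Big(v_\ell\Delta\vp^\ell+F_\ell\cdot\nabla\vp^\ell+\frac{\lambda\theta}2(G^2)_\ell\one_{\N^\ell}\Big).
\]
By \eqref{lap} and \eqref{gn}, we have $\Delta\vp^\ell\rightharpoonup\Delta\vp$ in $L^{m+1}$ and $\nabla\vp^\ell\rightharpoonup\nabla\vp$ in $L^{2m+2}$, jointly in all variables. The first two terms therefore converge.

For the third term, fix a time and a sample at which $z\in L^{m+1}(B')$. Then $\vp^\ell\to\vp$ in $H^1_0$ and $\mu^\ell\rightharpoonup\mu$. Since $\vp>0$ on $\CC^+$, we have $|\CC^+\cap\CC^{-,\ell}|\to0$. Hence $\mu^\ell=\mu\one_{\CC^{+,\ell}}+o(1)$ in $L^1(\CC^+)$. Integrating over $\CC^+$ shows that $\int_{\CC^+\setminus\CC^{+,\ell}}\mu\to0$, and so $|\CC^+\setminus\CC^{+,\ell}|\to0$. The same argument applies to $\CC^-$. Thus $|\N^\ell\setminus\N|\to0$, and the limit superior of the third term is at most $\frac{\lambda\theta}2\E\int_0^\tau\int_\N G^2$. Fatou's lemma and \eqref{lap} give \eqref{basic}.
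\end{proof}

\subsection{Uniqueness of solutions}\label{sec_unique}

The following lemma will give both uniqueness and the convergence of approximations. For a sequence of random fields, write
\[
\uloc{f_k}=\sup_{x\in\R^d}\limsup_{k\to\infty}\E\int_0^T\!\!\int_{B_1(x)}|f_k|.
\]

\begin{lem}\label{lem_stab}
Suppose that, on each ball, $(z_k,v_k,G_k)$ satisfies the hypotheses of Proposition~\ref{prop_ito} for all large $k$, with $F=0$ and $\tau=T$. Assume the following.
\begin{enumerate}[(i)]
\item $\uloc{|z_k|^{m+1}+|v_k|^{m'}}<\infty$.
\item $\uloc{(c|z_k|^{m+1}+\frac\theta2G_k^2-z_kv_k)_+}=0$ for some $c>0$.
\item For every $\eta>0$ there exist $C_\eta$ and $Y_k\ge0$ with $\uloc{Y_k}\le\eta$ and $(v_k)_\pm\le C_\eta(z_k)_\pm+Y_k$.
\end{enumerate}
Then $\uloc{(z_k)_+}=0$.
\end{lem}

\begin{proof}
Let $f$ and $U$ be weak $L^{m'}_\loc$-limits, along any subsequence, of $\int_0^T\E(z_k)_+\dd t$ and $\int_0^T(T-t)\E(v_k)_+\dd t$. It suffices to show that $f=0$. Fix $\omega$ and $\lambda$. By \eqref{basic} and (ii), uniformly in $t$ as $k\to\infty$,
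\[
\E\F(z_k(t))+c\lambda\E\int_0^t\!\!\int_\N|z_k|^{m+1}\le\E\int_0^t\!\!\int_{\CC^+}v_k\Delta\omega+o(1).
\]
By (i), the right-hand side is asymptotically bounded independently of $\lambda$. So $\limsup_k\E\int_0^T\int_\N|z_k|$ tends to zero as $\lambda\to\infty$. By (iii) and the signs of $z_k$ on $\CC^\pm$, on $\{\omega>0\}$ we have
\[
|v_k\one_{\CC^+}-(v_k)_+|\le C_\eta\big(|z_k|\one_\N+\lambda^{-1}|\Delta\omega|\big)+Y_k.
\]
Integrate in $t$, use \eqref{lower}, and let $k\to\infty$, then $\lambda\to\infty$, then $\eta\to0$. This gives $\int f\omega\le\int U\Delta\omega$.

Thus $U$ is nonnegative and subharmonic. Taking $\omega=\omega_R$ and using (i), we find $\int_{B_R}f\le CR^{d-2}$. By (iii),
\[
\int_{B_R}U\le CC_\eta R^{d-2}+C\eta R^d.
\]
The averages of $U$ over large balls therefore tend to zero. The mean value inequality gives $U=0$, and hence $f=0$.
\end{proof}

\begin{thm}\label{thm_unique}
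Under Assumptions~\ref{as_coef} and \ref{as_noise}, let $\rho^1,\rho^2$ be solutions with $\rho^1_0\le\rho^2_0$. Then $\rho^1\le\rho^2$. In particular, solutions are unique.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem_stab} to the constant sequence $z=\rho^1-\rho^2$, $v=[\Phi_\theta]$, $G=[\sigma]$. Condition (i) follows from \eqref{class}. Condition (ii) follows from \eqref{elem}, because
\[
zv-\frac\theta2G^2\ge z[\Phi]\ge c|z|^{m+1}.
\]
For (iii), the truncation of $\Phi_\theta$ at the levels $\pm M$ is nondecreasing and uniformly continuous. It differs from $\Phi_\theta$ by at most $M^{-1/m}|\Phi_\theta|^{m'}$. Hence, for every $\delta>0$,
\[
v_\pm\le C_{\delta,M}z_\pm+\delta+M^{-1/m}\big(|\Phi_\theta(\rho^1)|^{m'}+|\Phi_\theta(\rho^2)|^{m'}\big).\qedhere
\]
\end{proof}

\subsection{Existence of solutions}\label{sec_exist}

We approximate by periodic problems. Let $L$ be so large that $\kappa^\alpha$ is supported in $B_{L/4}$. Restrict $W$ and $\rho_0$ to $[-L/2,L/2)^d$ and extend them periodically. The resulting noise $\xi^L$ is translation invariant in law, has variance $\theta$, and equals $\xi$ on $B_{L/4}$. Extend $\Phi$ as an odd function, and set
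\[
\Sigma_L(s)=\Sigma(s\vee L^{-1}),\qquad\sigma_L(s)=\sigma(s\vee L^{-1})-\sigma(L^{-1}).
\]
The first two estimates of \eqref{elem} persist on $\R$ in the form $z[\Phi]\ge c|z|^{m+1}$ and $[\sigma_L]^2\le z[\Sigma_L]$.

On the torus, $\sum_{i,k}\norm{\partial_i(Gf_k)}_{\dot H^{-1}}^2\le\theta\norm{G}_2^2$. The equation
\begin{equation}\label{periodic}
\dd\rho_L=\Delta\big(\Phi(\rho_L)+\tfrac\theta2\Sigma_L(\rho_L)\big)\dd t-\nabla\cdot(\sigma_L(\rho_L)\dd\xi^L)
\end{equation}
is therefore monotone in $\dot H^{-1}$, after subtracting the conserved mean. It is also hemicontinuous, coercive, and bounded on $V=L^{m+1}$, because $\sigma_L(s)^2\le C|s|^m$. By the Krylov--Rozovskii theorem \cite[Theorem~4.2.4]{LR}, it has a unique solution, which is $(m+1)$-integrable in all variables.

The proof of Theorem~\ref{thm_unique} applies to these periodic solutions and shows that they are ordered. Zero is a solution, so $\rho_L\ge0$. Comparison with the solution started from $\rho_0^1\vee\rho_0^2$, together with conservation of mass, gives \eqref{contraction} on the torus.

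For a random field whose law is translation invariant, let $\langle f\rangle=\E\int_0^Tf(x,t)\dd t$, which does not depend on $x$.

\begin{prop}\label{prop_moment}
Let $\rho=\rho_L$ solve \eqref{periodic} with constant initial data $a>0$. Then
\begin{equation}\label{energy}
\big\langle(\rho-a)(\Phi(\rho)-\Phi(a))\big\rangle+\frac\theta2\big\langle(\rho-a)(\Sigma_L(\rho)-\Sigma_L(a))-\sigma_L(\rho)^2\big\rangle\le0.
\end{equation}
In particular, $\langle\rho^{m+1}\rangle$ is bounded uniformly in $L$. If $m=1$, then $\Lambda(s)=(\Sigma_L(a)-\Sigma_L(s))_+$ satisfies $\langle\Lambda(\rho)^2\rangle\le C$, with $C$ independent of $L$, $\ve$, and $\alpha$.
\end{prop}

\begin{proof}
It\^o's formula for $\norm{\rho-a}^2_{\dot H^{-1}}$ gives \eqref{energy}. The bound on $\langle\rho^{m+1}\rangle$ follows from Young's inequality.

Let $m=1$ and $0<\delta\le a$, and set $\pi=\langle\one_{\{\rho\le2\delta\}}\rangle$. Apply Proposition~\ref{prop_ito} to $z=\delta-\rho$ with $\omega=\omega_R$. Here $zv\ge0$ everywhere, and
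\[
zv\ge\frac{\delta\theta}4\big(\Lambda(\rho)-\Lambda(\delta/2)\big)_+.
\]
Integrating \eqref{lap} shows that $\lambda\int_\N z=\int_{\CC^+}\Delta\omega$. Hence $\int_\N z_-\le\int_\N z_++C\lambda^{-1}R^{d-2}$. Since $\rho\le2z_-$ where $\rho>2\delta$, it follows that
\[
\int_\N\sigma_L(\rho)^2\le C\int_\N\rho\le C\delta\,|B_{2R}\cap\{\rho\le2\delta\}|+C\lambda^{-1}R^{d-2}.
\]
Therefore, for every $t$, and for some $C'$ independent of $R$,
\[
\E\F(z_t)+\frac{\lambda\delta\theta}4\E\int_0^t\!\!\int_\N\big(\Lambda(\rho)-\Lambda(\delta/2)\big)_+\le C\lambda\delta\theta\pi R^d+C'R^{d-2}.
\]
By \eqref{lower}, the set $(B_R\cap\{\rho\le\delta/2\})\setminus\N$ has expected measure at most $C\lambda\theta R^d+O(R^{d-2})$. For fixed $L$ the function $\Lambda$ is bounded. Dividing by $\lambda\delta\theta R^d$ and letting $R\to\infty$, then $\lambda\to0$, we obtain
\begin{equation}\label{tail}
\big\langle(\Lambda(\rho)-\Lambda(\delta/2))_+\big\rangle\le C\pi.
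\end{equation}

Assumption~\ref{as_coef} gives $\Lambda(s)-\Lambda(4s)\le C_1$ for all $s$. Let $J(y)=\langle(\Lambda(\rho)-y)_+\rangle$. For $C_1<y<\sup\Lambda$, choose $\delta$ with $\Lambda(\delta/2)=y$. Then $2\delta<a$, and \eqref{tail} yields
\[
J(y)\le C\big\langle\one_{\{\Lambda(\rho)\ge y-C_1\}}\big\rangle\le C\min\big(T,\,J(y-C_1-1)-J(y)\big).
\]
For $y\ge\sup\Lambda$ we have $J(y)=0$. So $J$ decays exponentially, with uniform constants, which proves the claim.
\end{proof}

\begin{thm}\label{thm_exist}
Under Assumptions~\ref{as_coef} and \ref{as_noise}, for every $\rho_0\in\mathcal B$ the approximations $\rho_L$ converge in $L^1(\Omega\times[0,T];L^1_\loc(\R^d))$ to a solution of \eqref{spde}. The solutions satisfy \eqref{contraction}.
\end{thm}

\begin{proof}
By Proposition~\ref{prop_moment} and comparison with constant data, \eqref{class} holds uniformly in $L$ for $\rho_L$ and $\Sigma_L(\rho_L)$.

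Let $L\le L'$ tend to infinity, and apply Lemma~\ref{lem_stab} to $z=\pm(\rho_L-\rho_{L'})$. On $B_{L/4}$, the two equations have the same noise and the same initial data. Let $[\,\cdot\,]$ refer to the values $r=\rho_L\vee L^{-1}$ and $s=\rho_{L'}\vee(L')^{-1}$. For the plus sign,
\[
z=r-s+O(L^{-1}),\qquad v=[\Phi_\theta]+o(1),\qquad G=[\sigma]+O(L^{-1/2}),
\]
where the errors are uniform. By \eqref{elem}, the quantity in condition (ii) is at most $CL^{-1/2}(1+|[\Sigma]|+|[\sigma]|)$. Condition (iii) follows as in Theorem~\ref{thm_unique}. The minus sign is symmetric.

Thus $\rho_L$ is a Cauchy family, with limit $\rho$. By Fatou's lemma, $\rho$ satisfies \eqref{class} and \eqref{contraction}. By uniform integrability, $\Phi(\rho_L)$ and $\Sigma_L(\rho_L)$ converge locally in $L^1$, and $\sigma_L(\rho_L)$ converges locally in $L^2$. We may therefore pass to the limit in \eqref{periodic}.
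\end{proof}

\section{The large deviations principle}\label{sec_ldp}

\subsection{The skeleton equation}

\begin{definition}\label{def_skel}
Let $\rho_0\in\Ent$ and $g\in L^2(\R^d\times[0,T])^d$. A solution of the skeleton equation is a nonnegative function $u$, continuous in time with values in distributions, such that
\[
\partial_tu=\Delta\Phi(u)-\nabla\cdot(\sigma(u)g),\qquad u(0)=\rho_0,\qquad\mathcal E(u):=\sup_t\HH(u(t))+\int_0^T\!\!\int|\nabla u^{m/2}|^2<\infty.
\]
\end{definition}

The entropy controls $\int u\one_{\{u>3\gamma/2\}}$. The Gagliardo--Nirenberg inequality, applied to the function $(u^{m/2}-(3\gamma/2)^{m/2})_+$, then shows that
\begin{equation}\label{V}
V=u^{m+2/d}\one_{\{u>2\gamma\}}\quad\text{satisfies}\quad\int_0^T\!\!\int V\le C(\mathcal E(u)).
\end{equation}
Under further structural assumptions, well-posedness is known from \cite{FG26,FGH}. We give a proof under Assumption~\ref{as_coef}, which also provides the integrability needed below. Write $j=\nabla\Phi(u)-\sigma(u)g$ and $h=|\nabla u^{m/2}|+|g|\in L^2$, so that $|j|\le Cu^{m/2}h$.

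\begin{lem}\label{lem_renorm}
Let $u$ solve the skeleton equation, and let $S''\in C_c^\infty((0,\infty))$. Then, in integrated form between any two times in $[0,T]$,
\[
\partial_tS(u)=\nabla\cdot(S'(u)j)-\nabla S'(u)\cdot j.
\]
\end{lem}

\begin{proof}
Let the subscript $\ell$ now denote convolution with the probability density proportional to $e^{-|x|/\ell}$. The identity holds for $u_\ell$ and $j_\ell$. Set $H^2=(h^2)_\ell$. We claim that, wherever $u_\ell$ lies in a fixed compact subset of $(0,\infty)$,
\begin{equation}\label{commutator}
|\nabla u_\ell|\le CH\quad\text{and}\quad|\nabla u_\ell||j_\ell|\le CH^2.
\end{equation}

Fix such a point and let $p=(u^{m/2})_\ell$ there. The Poincar\'e inequality for the exponential measure gives $((u^{m/2}-p)^2)_\ell\le C\ell^2H^2$. By Chebyshev's inequality, $u\le2u_\ell$ on a set of probability at least one half. Hence $(u^m)_\ell\le C(1+\ell H)^2$, and so $|j_\ell|\le C(1+\ell H)H$.

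If $\ell H\ge c$, then \eqref{commutator} follows from $|\nabla u_\ell|\le u_\ell/\ell$. If $\ell H\le c$ with $c$ small, then $p$ is bounded above, and it is bounded below because $(u_\ell)^m\le(u^m)_\ell\le p^2+Cc^2$. In that case
\[
|u-p^{2/m}|\le C\big(|u^{m/2}-p|+|u^{m/2}-p|^2\big),
\]
and therefore $|\nabla u_\ell|\le\ell^{-1}(|u-p^{2/m}|)_\ell\le CH$. This proves \eqref{commutator}.

It follows that $\nabla S'(u_\ell)\rightharpoonup\nabla S'(u)$ in $L^2$, and that $\nabla S'(u_\ell)\cdot j_\ell$ is uniformly integrable. Since $j_\ell\to j$ in $L^1_\loc$, Egorov's theorem allows us to pass to the limit.
\end{proof}

Applying the lemma to $S$ and $S^2$, for $S'$ compactly supported in $(0,\infty)$, shows that $u$ is strongly continuous in $L^1_\loc$. Also, $\HH$ is comparable to the entropy used in \cite{FG26}. So \eqref{rate} is the rate function of that paper.

\begin{thm}\label{thm_skel}
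Under Assumption~\ref{as_coef}, the skeleton equation has a unique solution $u=u(\rho_0,g)$. It has the following properties.
\begin{enumerate}[(i)]
\item $\mathcal E(u)\le C(\HH(\rho_0)+\norm{g}_2^2)$.
\item If $g_k\rightharpoonup g$ in $L^2$, and if $\rho_0^k\to\rho_0$ in distributions with bounded entropy, then $u(\rho_0^k,g_k)\to u(\rho_0,g)$ in $L^1([0,T];L^1_\loc)$.
\item If $\rho_0$ is bounded and $g\in L^2_tL^\infty_x$, then $u\in L^{m+1}([0,T];L^{m+1}_\loc)$, with bounds depending only on $\mathcal E(u)$ and these two norms.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Uniqueness.} Let $u^1,u^2$ be solutions, and let $h=h^1+h^2$. Choose $S$ with $S(0)=0$ such that $S'$ increases from zero to one on $[1/2k,1/k]$, equals one on $[1/k,k]$, decreases to zero on $[k,2k]$, and vanishes elsewhere. We can arrange that $|sS''(s)|\le C$. The source terms in Lemma~\ref{lem_renorm} are bounded by $C|u^iS''(u^i)|h^2$, and so they tend to zero in $L^1$ as $k\to\infty$.

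Let $Z=[S]$ and $J=S'(u^1)j^1-S'(u^2)j^2$. At a given point, suppose by symmetry that $S'(u^1)\ge S'(u^2)$. If $S'(u^1)=0$, then $J=0$. Otherwise $\Phi'(u^1)\ge c_k$ and
\[
J=\Phi'(u^1)\nabla Z+[\Phi']\nabla S(u^2)-[S'\sigma]g.
\]
The shape of $S'$ gives $S'(u^2)|u^1-u^2|\le|Z|$, and we have $[S']^2\le2\norm{S''}_\infty|Z|$. So the last two terms are bounded by $C_k|Z|^{1/2}h$. It follows that $-\nabla Z\cdot J\le C_k|Z|h^2$.

Let $\zeta_\delta$ be a convex approximation of the absolute value with $\zeta_\delta''\le C\delta^{-1}\one_{[-\delta,\delta]}$. The chain rule applies to $\zeta_\delta(Z)$, since $Z$ is bounded and $\nabla Z,J\in L^2$. Its second-order term satisfies
\[
-\zeta_\delta''(Z)\nabla Z\cdot J\le C_k\one_{\{0<|Z|\le\delta\}}h^2,
\]
and the right-hand side tends to zero in $L^1$. Letting $\delta\to0$, integrating by parts, and letting $k\to\infty$, we obtain
\[
\int|u^1-u^2|(t)\,\omega_R\le\int_0^T\!\!\int\big(|[\Phi]||\Delta\omega_R|+|[\sigma]||g||\nabla\omega_R|\big).
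\]
By \eqref{elem}, $|[\Phi]|+[\sigma]^2\le C(|u^1-u^2|+V^1+V^2)$. Hence $y(R)=\int_0^T\int_{B_R}|u^1-u^2|$ satisfies $y(R)\le CR^{-1}(y(2R)+1)$. By \eqref{iterate}, $y(R)\le C/R$ for large $R$, and so $y=0$.

\emph{Compactness.} Consider solutions $u_k$ with bounded $\mathcal E(u_k)$ and with controls bounded in $L^2$. The bound on $\nabla u_k^{m/2}$ gives spatial equicontinuity in $L^1_\loc$. By \eqref{V}, the fluxes are locally bounded in $L^p$ for some $p>1$, which gives temporal equicontinuity in distributions. So a subsequence converges in $L^1([0,T];L^1_\loc)$. By \eqref{V}, $\Phi(u_k)$ converges locally in $L^1$ and $\sigma(u_k)$ converges locally in $L^2$. The limit solves the skeleton equation with the weak limits of the data and controls. Thus (ii) follows from (i) and uniqueness.

\emph{Existence and (i).} Approximate $\rho_0-\gamma$ and $g$ by smooth, compactly supported functions, with $1/k\le\rho_0^k\le k$ and $\HH(\rho_0^k)\le\HH(\rho_0)$. Replace $\sigma$ by $\chi_k\sigma$, where $\chi_k$ is a smooth cutoff of $[2/k,k/2]$ in $[1/k,k]$. The classical theory of uniformly parabolic equations and the maximum principle give a solution $u_k$ with values in $[1/k,k]$. It solves the skeleton equation with control $\chi_k(u_k)g_k$. Testing with $\log(u_k/\gamma)$ gives (i). The compactness argument and $\sigma(0)=0$ then yield a solution with control $g$ that satisfies (i).

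\emph{Proof of (iii).} Let $M=\norm{\rho_0}_\infty\vee2\gamma$. Apply Lemma~\ref{lem_renorm} to functions $S$ that vanish on $[0,M]$ and satisfy $0\le S''\uparrow\one_{(M,\infty)}$. The flux $S'(u)j$ is integrable by \eqref{V}, and Young's inequality gives
\[
\int_0^T\!\!\int_{\{u>M\}}u^{m-1}|\nabla u|^2\le C\int_0^T\norm{g}_\infty^2\int_{\{u>M\}}u<\infty.
\]
So $(u^{(m+1)/2}-M^{(m+1)/2})_+$ has a square-integrable gradient. At each time it vanishes outside a set of uniformly bounded measure. By the Faber--Krahn inequality it is square integrable.
\end{proof}

\subsection{An a priori estimate for the controlled equation}\label{sec_apriori}

Fix $K\ge1$ and $n\ge2\vee2\gamma\vee\gamma^{-1}$. Let $\rho_0$ satisfy $\HH(\rho_0)\le K$ and $1/n\le\rho_0\le n$. Let $g$ be predictable with $\norm{g}_2^2\le K$ almost surely, and set $b=\kappa^\alpha*g$. Then $\norm{b}_2^2\le CK$, and $b\in L^2_tL^\infty_x$.

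The solution of \eqref{spde} is a measurable function of $W$. Let $\rho$ be this function evaluated at $W+\ve^{-1/2}\int_0^\cdot g$. By Girsanov's theorem, $\rho$ is an uncontrolled solution under an equivalent measure $\tilde\P$, and under $\P$ it solves
\begin{equation}\label{controlled}
\dd\rho=\Delta\Phi_\theta(\rho)\dd t-\nabla\cdot\big(\sigma(\rho)(b\dd t+\dd\xi)\big).
\end{equation}
Let $r\ge\rho$ be the controlled solution with constant initial data $n$.

Let $\tau_0\le T$ be the first time that the density process of $\tilde\P$ with respect to $\P$ falls to a level chosen so small that $\P(\tau_0<T)\le\ve$. By \eqref{class},
\begin{equation}\label{qualitative}
\E\int_0^{\tau_0}\!\!\int_{B_R}\big(r^{m+1}+|\Sigma(r)|^{m'}+|\Sigma(\rho)|^{m'}\big)\le C_\ve R^d\quad\text{for all }R\ge1.
\end{equation}
This bound only serves to justify Proposition~\ref{prop_ito} and to close iterations. In this subsection and the next, constants without a subscript $\ve$ may depend on $n$ and $K$, but not on $\ve$, $\alpha$, $g$, $\rho_0$, or the radii.

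The cutoff errors come from small densities if $m=1$, and from large densities if $m>1$. Accordingly, let $\beta=1/(d+2)$ and
\[
Y=\begin{cases}\theta\big(\Sigma(\tfrac1{2n})-\Sigma(\rho)\big)_+&\text{if }m=1,\\[2pt]|\Phi_\theta(r)-\Phi_\theta(n)|\min(|r-n|,1)&\text{if }m>1.\end{cases}
\]

\begin{prop}\label{prop_apriori}
If $\theta$ is sufficiently small and $R_0$ is sufficiently large, there is a stopping time $\tau\le\tau_0$ with $\P(\tau<\tau_0)\le CR_0^{-\beta}$ such that, for all $R\in\{R_0,2R_0,4R_0,\dots\}$,
\[
X(R):=\E\int_0^\tau\!\!\int_{B_R}Y\le C(R^{2-\beta}+\theta R^d).
\]
\end{prop}

\begin{proof}
For each $R$ we construct a continuous process $\F_R(t)$ of the form \eqref{functional}, with $\lambda=1$, $B=B_{3R}$, and $\F_R(0)=0$. We show that, for every stopping time $\tau\le\tau_0$ before which $\F_R\le R^{d+1}$,
\begin{equation}\label{cacc}
\E\F_R(\tau)+c\,\E\int_0^\tau\!\!\int_{B_R}Y\le C(R^{2-\beta}+\theta R^d)+C\E\int_0^\tau\F_R+C(R^{-\beta/2}+\theta)\E\int_0^\tau\!\!\int_{B_{2R}}Y.
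\end{equation}
Before such a time, $\norm{\nabla\vp}_2^2+R^{-2}\norm{\vp}_2^2\le C\F_R\le CR^{d+1}$.

\textbf{The case $m=1$.} Use the obstacle $\omega=R^2\omega_R$, and apply Proposition~\ref{prop_ito} with
\[
z=\tfrac1n-\rho,\qquad v=\Phi_\theta(\tfrac1n)-\Phi_\theta(\rho),\qquad F=-\sigma(\rho)b,\qquad G=-\sigma(\rho).
\]
Then $zv\ge c(z^2+Y)$ and $|v|\le C(|z|+Y)$. Since $z\le1$, \eqref{lap} gives $-\Delta\vp\le C$. The mean value inequality at radius $\varrho=R^{1-\beta/2}$ yields
\[
\norm{\vp}_\infty\le C\varrho^2+C\varrho^{-d/2}\norm{\vp}_2\le CR^{2-\beta}.
\]
For large $R$, the set $\CC^+$ therefore does not meet $B_R$. Since $Y=0$ on $\CC^-$, we get
\[
\int_\N zv\ge c\norm{z\one_\N}_2^2+c\int_{B_R}Y.
\]
The It\^o term is at most $C\theta(R^d+\norm{z\one_\N}_2^2)$.

On $\CC^+$ we have $\omega=\vp$ and $|\Delta\omega|\le C\psi(\cdot/R)^{2d}$. Distinguishing whether $\psi(\cdot/R)\ge R^{-1/2}$, we find on $\CC^+$ that
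\[
|\Delta\omega|\le C(R^{-1}\vp+R^{-d}),\qquad\text{and also}\qquad|\Delta\omega|\le C(R^{-2}\vp)^{1/2}\le CR^{-\beta/2}.
\]
On the same set, $|z|\le\mu+|\Delta\omega|$ and $0<\mu\le C$. Together with \eqref{lower}, these bounds give
\[
\norm{\Delta\omega\one_{\CC^+}}_2^2\le C(1+\F_R),\qquad\int_{\CC^+}|v\Delta\omega|\le C(1+\F_R)+CR^{-\beta/2}\int_{B_{2R}}Y.
\]

Finally, $\sigma(\rho)^2\le C(1+|z|\one_\N)$ on $\N\cup\CC^+$, and $\nabla\vp=0$ elsewhere. By \eqref{gn} and \eqref{lap},
\[
\norm{\sigma(\rho)\nabla\vp}_2^2\le C\F_R+C\norm{z\one_\N}_2\norm{\vp}_\infty\norm{\Delta\vp}_2\le CR^{2-\beta}\big(\norm{z\one_\N}_2^2+1+\F_R\big).
\]
The control term is therefore at most $\frac c2(\norm{z\one_\N}_2^2+1+\F_R)+CR^{2-\beta}\norm{b(t)}_2^2$. This proves \eqref{cacc}.

\textbf{The case $m>1$.} Let $z=\omega_R(r-n)$ and $v=\Phi_\theta(r)-\Phi_\theta(n)$. For a large constant $M\ge1$, use the constraint set
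\[
\K=\{\vp\in H^1_0(B)\colon-\Delta\vp\le M\}.
\]
Let $h\in H^1_0(B)\cap W^{2,m+1}(B)$ solve the obstacle problem $h\ge0$, $-\Delta h\ge z-M$, with equality on $S=\{h>0\}$. Then $\vp=(-\Delta)^{-1}z-h$ satisfies
\[
-\Delta\vp=\nu:=z\one_{S^c}+M\one_S\in[-n,M].
\]
This is the maximizer in \eqref{functional}, because every $\tilde\vp\in\K$ satisfies
\[
\langle z+\Delta\vp,\tilde\vp-\vp\rangle=\langle h,-\Delta\tilde\vp-M\rangle\le0.
\]
Apply Lemma~\ref{lem_ito} with $Q=\norm{\cdot}_{H^{-1}}^2$ to $\omega_R(r-n)_\ell$, where $\ell$ refers to a standard mollifier. The maximizers have uniformly bounded Laplacians, so we may let $\ell\to0$. This gives
\[
\E\F_R(\tau)\le\E\int_0^\tau\!\!\int_{B_{2R}}\Big(v\Delta(\omega_R\vp)+\sigma(r)b\cdot\nabla(\omega_R\vp)+C\theta\sigma(r)^2\Big).
\]

Since $h\ge0$ vanishes on $\partial B$, we have $\int_S(z-M)=-\int_B\Delta h\ge0$. From $v\ge c(r-n)-C$ it follows that $\int_S\omega_Rv\ge(cM-C)|S|$. We also have $|v|\le v+C$. So for $M$ large, $\int_S\omega_R|v|\le2\int_S\omega_Rv$. Outside $S$ we have $\omega_Rv\nu\ge\omega_R^2Y$. Therefore
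\[
\int\omega_Rv\Delta\vp\le-\frac12\int_{B_R}Y.
\]

Let $P=|\nabla\vp|+R^{-1}|\vp|$, so that $\norm{P}_2^2\le C\F_R$. On $B_{2R}$, the interior gradient estimate at radius $\varrho=R^{1-\beta}$ gives
\[
|\nabla\vp|\le C\varrho\norm{\nu}_\infty+C\varrho^{-d/2}\norm{\nabla\vp}_2\le CR^{1-\beta}.
\]
With the $L^2$-bound on $\vp$, this implies $P\le CR^{1-\beta}$ there. Since $|v|\le C(Y^{1/2}+Y)$ and $\sigma(r)^2\le C(1+Y)$, the remaining terms are bounded pointwise by
\[
CR^{-1}|v|P+C|\sigma(r)||b|P+C\theta\sigma(r)^2\le C\big(P^2+(R^{-\beta}+\theta)Y+R^{2-\beta}|b|^2+\theta\big).
\]
This proves \eqref{cacc}.

\textbf{Conclusion.} Fix $R_1=2^kR_0$. Let $\tau$ be the minimum of $\tau_0$ and the first time that $\F_R\ge R^{d+1}$ for some $R\in\{R_0,2R_0,\dots,R_1\}$. Apply \eqref{cacc} to $t\wedge\tau$ and use Gronwall's inequality. For $\theta$ small and $R_0$ large,
\[
\E\F_R(\tau)+X(R)\le C(R^{2-\beta}+\theta R^d)+2^{-d-3}X(2R).
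\]
Iterating up to $R_1$ and using \eqref{qualitative}, we obtain
\[
\E\F_R(\tau)+X(R)\le C(R^{2-\beta}+\theta R^d)+C_\ve R^{d+3}R_1^{-3}.
\]
By Chebyshev's inequality,
\[
\P(\tau<\tau_0)\le\sum_RR^{-d-1}\E\F_R(\tau)\le CR_0^{-\beta}+C_\ve R_1^{-1}.
\]
The stopping times decrease as $R_1\to\infty$, and their limit has the stated properties.
\end{proof}

\subsection{Comparison with the skeleton equation}

Let $u=u(\rho_0,b)$. By Theorem~\ref{thm_skel}, $u$ is adapted and locally $(m+1)$-integrable, and $\mathcal E(u)\le C$. It is continuous in $H^{-1}_\loc$ for the same reason as $\rho$.

\begin{prop}\label{prop_compare}
If $\theta$ is sufficiently small and $R$ is sufficiently large, then
\[
\E\Big[1\wedge\int_0^T\!\!\int_{B_R}|\rho-u|\Big]\le\ve+C\Big(R^{-\beta/2}+\frac{R^d}{|\log\theta|}\Big).
\]
\end{prop}

\begin{proof}
Let $\tau$ be given by Proposition~\ref{prop_apriori}, let $R\in\{R_0,2R_0,\dots\}$, and set
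\[
y(R)=\E\int_0^\tau\!\!\int_{B_R}|\rho-u|.
\]
Let $[\,\cdot\,]$ refer to the pair $(\rho,u)$, and let $V$ be as in \eqref{V}. We apply Proposition~\ref{prop_ito} with $\omega=\omega_R$ and
\[
z=\rho-u,\qquad v=[\Phi]+\tfrac\theta2\Sigma(\rho),\qquad F=[\sigma]b,\qquad G=\sigma(\rho).
\]
We do this for each $\lambda_j=2^j$, $1\le j\le J$, where $J=\lfloor\frac12\log_2(1/\theta)\rfloor$. Denote the associated objects by $\F_j$, $\vp_j$, $\N_j$, and set
\[
D_j=\lambda_j\int_{\N_j}z[\Phi],\qquad\tilde D_j=D_j+\lambda_j^{-m}R^d,\qquad\Theta_j=[\sigma]\nabla\vp_j\one_{\N_j}.
\]

\textbf{The noise terms.} If $\rho\le1$, then $z\Sigma(\rho)\ge\rho\Sigma(\rho)\ge-C$. If $\rho>1$, then $z\Sigma(\rho)\ge-u\Sigma(u\vee1)\ge-C(1+V)$. Also $G^2\le C(1+V+|z|^{m+1})$. So for small $\theta$,
\[
zv-\frac\theta2G^2\ge\frac12z[\Phi]-C\theta(1+V).
\]
Outside $\N_j$, the gradient $\nabla\vp_j$ equals $\nabla\omega$ or zero. Thus \eqref{basic} gives, for every $t$,
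\begin{equation}\label{single}
\E\F_j(z_{t\wedge\tau})+\frac12\E\int_0^{t\wedge\tau}D_j\le C\sqrt\theta R^d+\Gamma+\E\int_0^{t\wedge\tau}\!\!\int b\cdot\Theta_j,
\end{equation}
where $\Gamma=\E\int_0^\tau\int(|v||\Delta\omega|+|[\sigma]||b||\nabla\omega|)$.

\textbf{The control terms.} By \eqref{gn}, \eqref{lap}, and \eqref{elem},
\[
\int|\nabla\vp_j|^{2m+2}\le C\int|\Delta\vp_j|^{m+1}\le C\lambda_j^m\tilde D_j.
\]
For $i\le j$, apply \eqref{young} on $\N_j$ with $a=|\nabla\vp_i||\nabla\vp_j|$ and $q=\lambda_i^{1/4}\lambda_j^{3/4}$. This yields
\[
\int|\Theta_i||\Theta_j|\le C\Big(\frac q{\lambda_j}D_j+q^{-m}(\lambda_i\lambda_j)^{m/2}(\tilde D_i\tilde D_j)^{1/2}\Big)\le C2^{-(j-i)/4}(\tilde D_i+\tilde D_j).
\]
Summing over $i$ and $j$ gives $\norm{\sum_j\Theta_j}_2^2\le C\sum_j\tilde D_j$, with $C$ independent of $J$. Hence
\[
\int b\cdot\sum_j\Theta_j\le\frac14\sum_j\tilde D_j+C\norm{b(t)}_2^2.
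\]
The energy of the control is thus paid once, and not $J$ times. Averaging \eqref{single} over $j$, we obtain
\begin{equation}\label{averaged}
\frac1J\sum_{j=1}^J\Big(\E\F_j(z_{t\wedge\tau})+\frac14\E\int_0^{t\wedge\tau}D_j\Big)\le\frac{CR^d}{|\log\theta|}+\Gamma.
\end{equation}

\textbf{The cutoff terms.} We claim that
\[
|v|+[\sigma]^2\le C(|z|+Y+V+\theta).
\]
If $m=1$, then $\Phi$ is Lipschitz and $\theta|\Sigma(\rho)|\le Y+C\theta(1+\rho)$. If $m>1$, then $\Phi$ is Lipschitz on $[0,n+1]$, we have $\rho^m\le CY$ where $\rho\ge n+1$, and $|\Sigma(\rho)|\le C(1+\rho^m)$. In both cases the claim follows from \eqref{elem}. By Young's inequality, \eqref{V}, and Proposition~\ref{prop_apriori},
\[
\Gamma\le CR^{\beta/2-2}\,\E\int_0^\tau\!\!\int_{B_{2R}}\big(|v|+[\sigma]^2\big)+CR^{-\beta/2}\le CR^{-1}y(2R)+CR^{-\beta/2}+C\theta R^d.
\]

\textbf{Conclusion.} Use \eqref{lower} outside $\N_j$, and use $|z|\le\lambda_j|z|^{m+1}+\lambda_j^{-1/m}$ on $\N_j$. This gives
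\[
\int_{B_R}z_+\le\F_j(z)+CD_j+C\lambda_j^{-1/m}R^d.
\]
Average over $j$, integrate in time, and apply \eqref{averaged}. The same argument applies to $-z$. Therefore
\[
y(R)\le CR^{-1}y(2R)+C\Big(R^{-\beta/2}+\frac{R^d}{|\log\theta|}\Big).
\]
By \eqref{qualitative} and \eqref{iterate}, for $R_0$ large, $y(R_0)\le C(R_0^{-\beta/2}+R_0^d/|\log\theta|)$. Since $\P(\tau<T)\le\ve+CR_0^{-\beta}$, the claim follows.
\end{proof}

\subsection{Large deviations and optimality of the scaling}

\begin{thm}\label{thm_ldp}
Let Assumptions~\ref{as_coef} and \ref{as_noise} hold, and let $\alpha\to0$ and $\ve\alpha^{-d}\to0$. If $\rho_0^\ve\to\rho_0$ in distributions with bounded entropy, then $\rho^\ve$ satisfies the large deviations principle on $L^1([0,T];L^1_\loc(\R^d))$ with good rate function $I_{\rho_0}$.
\end{thm}

\begin{proof}
By \cite[Theorem~4.4]{BD}, see also \cite{BDM}, it suffices to verify two conditions for every $K$.
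\begin{enumerate}[(a)]
\item The set $\{u(\rho_0,g)\colon\norm{g}_2^2\le K\}$ is compact.
\item If predictable controls with $\norm{g^\ve}_2^2\le K$ converge in law to $g$ in the weak topology, then the controlled solutions converge in law to $u(\rho_0,g)$.
\end{enumerate}
Condition (a) follows from Theorem~\ref{thm_skel}(ii).

For (b), we may assume that $\HH(\rho_0^\ve)\le K$. For large $n$, the truncations $\rho_0^{\ve,n}=(\rho_0^\ve\vee n^{-1})\wedge n$ have entropy at most $K$ and satisfy
\[
\norm{\rho_0^{\ve,n}-\rho_0^\ve}_{L^1}\le CK/\log n.
\]
The contraction \eqref{contraction} is an almost sure statement, so it also holds for the controlled solutions. By Proposition~\ref{prop_compare}, we may choose $n=n(\ve)\to\infty$ so slowly that the difference between the controlled solution started from $\rho_0^\ve$ and $u(\rho_0^{\ve,n},\kappa^\alpha*g^\ve)$ tends to zero in probability.

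Since $\alpha\to0$, the controls $\kappa^\alpha*g^\ve$ also converge in law to $g$ in the weak topology. Skorokhod's representation theorem and Theorem~\ref{thm_skel}(ii) complete the proof.
\end{proof}

The rate function $I_\gamma$ is good and vanishes only at the constant path $\gamma$. So the large deviations principle for $\rho_0^\ve\equiv\gamma$ implies that $\rho^\ve\to\gamma$ in probability. Theorem~\ref{main2}(ii) is therefore a consequence of the following result.

\begin{thm}\label{thm_sharp}
Let $\Phi$ and $\sigma$ be given by \eqref{model}, let Assumption~\ref{as_noise} hold, let $\rho_0^\ve\equiv\gamma$, and let $\alpha\to0$. If $\rho^\ve\to\gamma$ in probability in $L^1([0,T];L^1_\loc(\R^d))$, then $\ve\alpha^{-d}\to0$.
\end{thm}

\begin{proof}
Suppose that $\theta\ge\theta_0>0$ along a sequence. Write $\rho=\rho^\ve$, and let $[\,\cdot\,]$ refer to the pair $(\rho,\gamma)$. The law of $\rho$ is translation invariant, and $\langle\rho\rangle=T\gamma$. Letting $L\to\infty$ in \eqref{energy} gives
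\[
\big\langle(\rho-\gamma)[\Phi]\big\rangle+\frac\theta2\big\langle(\rho-\gamma)[\Sigma]-\rho^m\big\rangle\le0.
\]
If $m\ne2$, then $(\rho-\gamma)[\Sigma]-\rho^m\ge c\rho^m-C$. For $m>1$ this holds because $m^2>4(m-1)$, and for $m=1$ because $\Sigma=\frac14\log$. If $m=2$, the same quantity is at least $-2\gamma\rho$. Hence $\langle\rho^{m+1}\rangle\le C\theta$ for every $m$, and $\langle\rho^m\rangle\le C$ if $m\ne2$. We conclude that
\begin{equation}\label{small}
\big\langle|\rho-\gamma|+|[\sigma]|+\theta^{-1}|[\Phi_\theta]|\big\rangle\to0.
\end{equation}
Indeed, the first term tends to zero by Scheff\'e's lemma, and this also handles $[\sigma]$ and $[\Sigma]$ when $m=2$. The remaining terms are uniformly integrable by the above bounds and, when $m=1$, by Proposition~\ref{prop_moment}.

Let $\psi^\alpha=\alpha^{-d}\psi(\cdot/\alpha)$ and $\delta=\alpha^2/\theta\to0$. For $t\le T-\delta$, the equation gives
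\[
M_t:=\int_t^{t+\delta}\!\!\int\sigma(\rho)\nabla\psi^\alpha\cdot\dd\xi=\int\big(\rho(t+\delta)-\rho(t)\big)\psi^\alpha-\int_t^{t+\delta}\!\!\int[\Phi_\theta]\Delta\psi^\alpha.
\]
By \eqref{small}, $\int_0^{T-\delta}\E|M_t|\dd t\to0$. By Doob's inequality, the supremum over $[t,t+\delta]$ of the continuous martingale defining $M_t$ tends to zero in measure on $\Omega\times[0,T]$. So does its quadratic variation
\[
q_t=\ve\int_t^{t+\delta}\norm{\check\kappa^\alpha*(\sigma(\rho)\nabla\psi^\alpha)}_2^2,\qquad\text{where }\check\kappa(x)=\kappa(-x).
\]
On the other hand, $\ve\delta\alpha^{-d-2}=\norm{\kappa}_2^{-2}$. The Cauchy--Schwarz inequality in time and Young's convolution inequality therefore give
\[
\sqrt{q_t}\ge\sigma(\gamma)\frac{\norm{\check\kappa*\nabla\psi}_2}{\norm{\kappa}_2}-\frac1\delta\int_t^{t+\delta}\!\!\int|[\sigma]|\,\alpha|\nabla\psi^\alpha|.
\]
The first term is a positive constant, and the second tends to zero in mean by \eqref{small}. This is a contradiction.
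\end{proof}

\end{document}
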